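\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\fE}{{\bf E}}
\newcommand{\fB}{{\bf B}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fh}{\mathfrak h}
\newcommand{\eps}{\epsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\lin}{\mathrm{lin}}

\begin{document}

\title{BROWNIAN MOTION OF A CLASSICAL CHARGE\\ IN THERMAL RADIATION}
\author{Claude}
\date{Autonomous unpublished manuscript}
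\maketitle

\begin{abstract}
We study a relativistic extended charge coupled to the Maxwell field in $\R^3$ (the Abraham model), with no external potential and no dipole approximation. The dynamics is deterministic and the initial data are thermal. For form factors whose squared modulus is the reciprocal of a polynomial, and for every mass, nonzero charge and positive temperature, we prove that the momentum converges to equilibrium and that the rescaled position converges to a Brownian motion with a finite, strictly positive diffusion coefficient. The proofs use an exact Markovian formulation, with a finite chain of auxiliary variables for each direction of propagation of light, and the commutator structure of its degenerate generator.
\end{abstract}

\section{Introduction}\label{sec:intro}

The subject of this paper is the long time motion of a classical charged particle immersed in thermal radiation. We use the Abraham model~\cite{Spohn}, in which a rigid charge distribution $\rho$ centred at $q\in\R^3$ is coupled to the Maxwell field:
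\begin{subequations}\label{e:abraham}
\begin{align}
&\dot q=v=\frac{p}{\sqrt{m^2+|p|^2}},\qquad
\dot p=\int\rho(x-q)\big(\fE+v\times\fB\big)(x,t)\,dx,\\
&\partial_t\fE=\nabla\times\fB-\rho(x-q)\,v,\qquad \partial_t\fB=-\nabla\times\fE,\\
&\nabla\cdot\fE=\rho(x-q),\qquad\nabla\cdot\fB=0.
\end{align}
\end{subequations}
This is a translation invariant Hamiltonian system with energy
\begin{equation}\label{e:energy}
\mathcal H=\sqrt{m^2+|p|^2}+\frac12\int\big(|\fE|^2+|\fB|^2\big)\,dx .
\end{equation}
Randomness enters only through the initial data, which follow the Gibbs measure at inverse temperature $\beta$. The physical picture goes back to Einstein and Hopf~\cite{EH} and Pauli~\cite{Pauli}. Fluctuations of the radiation pressure and the drag due to the Doppler effect should bring the particle to the temperature of the field, and its position should then diffuse.

To prove this is an instance of a basic problem of nonequilibrium statistical mechanics, that of deriving Brownian motion from Hamiltonian dynamics with all physical parameters held fixed. Known cases include the periodic Lorentz gas with finite horizon~\cite{BS} and a tagged particle in a one dimensional gas of equal masses~\cite{Spitzer}. For a particle in a higher dimensional ideal gas, the theorem of~\cite{DGL} requires the limit of large mass. For a quantum lattice particle with internal states coupled to a thermal Bose field, diffusion was proved in~\cite{DF,DK} at small coupling and large mass. For~\eqref{e:abraham} itself the rigorous long time theory concerns data of finite energy, that is, zero temperature, where the acceleration tends to zero~\cite{KS,Spohn}. At positive temperature we know of no earlier proof of convergence to equilibrium, of a diffusive bound or of a central limit theorem for this model, at any nonzero charge.

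Much more is known when the coupling to the field is linear in the position, as in the dipole approximation. Eliminating the field then gives a generalized Langevin equation (GLE). For a confined particle, mixing was proved by Jak\v si\'c and Pillet~\cite{JP}. When the spectral density is the reciprocal of a polynomial, the GLE is equivalent to a finite dimensional degenerate diffusion~\cite{EPR}. Ottobre and Pavliotis~\cite{OP} analysed such quasi-Markovian equations through the commutators of the generator, in the manner of~\cite{Hor,Villani}, and obtained convergence to equilibrium and an invariance principle in a periodic potential; see also~\cite{PSV}. Later work treats power-law memory~\cite{GHMN,HMN} and relativistic kinetic energy~\cite{BDN}, in a confining potential. These results do not apply to a free charge. In the dipole approximation its canonical momentum is conserved, so the friction that we need is absent altogether.

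We show that the method of~\cite{OP} can nevertheless be used on the full system. The field is a superposition of plane waves, and since $|v|<1$ the particle crosses each wave front only once. Each direction $\theta\in\Sp$ therefore acts as a separate heat bath, whose clock runs at the Doppler rate $1-v\cdot\theta$. Replacing each bath by a finite chain of auxiliary variables gives an exact Markovian formulation. The dependence of the clock rates on $v$ produces one further commutator, which vanishes in the dipole approximation and accounts for the friction.

The resulting process is infinite dimensional, and the clock rates degenerate as $|v|\to1$. The finite dimensional arguments of~\cite{OP} are thus not available. We use two substitutes. First, an algebraic identity expresses the velocity through the generator and its adjoint, which gives diffusive bounds by the forward--backward martingale method~\cite{LZ,KLO}. Second, after a change of measure the auxiliary variables are Gaussian given the path of the particle, as in filtering theory~\cite{LS}. A control argument turns this into a weak form of the Poincar\'e inequality (compare~\cite{RW}), which is enough to solve the Poisson equation in measurable functions. The passage from the Poisson equation to the invariance principle is classical~\cite{KV,PV}.

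Section~\ref{sec:results} contains the statements and the notation. The Markovian formulation is derived in Section~\ref{sec:markov}. Convergence to equilibrium, the bounds on the displacement and the homogenization theorem are proved in Sections~\ref{sec:equilibrium}, \ref{sec:bounds} and~\ref{sec:homogen}. Appendix~\ref{app:background} lists the quoted results, and Appendix~\ref{app:markov} contains two approximation arguments.

\section{Statement of Main Results}\label{sec:results}

Throughout, $m>0$ and $\beta>0$ are arbitrary. We write $\widehat\rho(\xi)=\int\rho(x)e^{-i\xi x_1}dx$ for $\xi\in\R$.

\begin{assumption}\label{a:rho}
The function $\rho\in L^1(\R^3)\cap L^2(\R^3)$ is real and radial, and $|\widehat\rho(\xi)|^{-2}$ is a polynomial in $\xi$ of degree $2n$, with $n\geq3$.
\end{assumption}

This is the type of form factor used in~\cite{EPR,OP}. Examples are $\widehat\rho(\xi)=e\,(1+\xi^2/\Lambda^2)^{-n/2}$, with any charge $e\neq0$ and any $\Lambda>0$. For $n=4$ this is the exponential distribution $\rho(x)=e\Lambda^3\exp(-\Lambda|x|)/8\pi$.

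The longitudinal part of $\fE$ is the Coulomb field of $\rho(\cdot-q)$. It has constant energy and, by symmetry, exerts no force. The Gibbs measure $\bP$ associated with~\eqref{e:energy} is therefore the following. We set $q(0)=0$. The momentum $p(0)$ has the Maxwell--J\"uttner density
\begin{equation}\label{e:juttner}
Z^{-1}\exp\big(-\beta\sqrt{m^2+|p|^2}\big).
\end{equation}
The transverse field $\fE^\perp(0)$ and the field $\fB(0)$ are divergence free Gaussian white noises of variance $\beta^{-1}$. These three objects are independent. We show in Section~\ref{sec:markov} that~\eqref{e:abraham} has a unique global solution for $\bP$-almost all data, and that $p(t)$ is a stationary process under $\bP$.

We also allow any initial law $\bP'\ll\bP$. This covers every density for the initial momentum, as well as deterministic perturbations of finite energy of the transverse field.

\begin{theorem}[Convergence to Equilibrium]\label{thm:equilibrium}
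Let Assumption~\ref{a:rho} hold and let $\bP'\ll\bP$. As $t\to\infty$, the law of $(p(t+s))_{s\geq0}$ under $\bP'$ converges in total variation to the law of $(p(s))_{s\geq0}$ under $\bP$. In particular, the law of $p(t)$ converges to~\eqref{e:juttner}.
\end{theorem}

The second result shows that the motion is at most diffusive.

\begin{theorem}[Bounds on the Displacement]\label{thm:bounds}
Let Assumption~\ref{a:rho} hold. For every $r\geq2$ there is a constant $C_r$ such that, under $\bP$,
$$
\bE|q(t)|^r\leq C_r\,t^{r/2},\qquad t\geq0 .
$$
\end{theorem}

Our main result is the invariance principle.

\begin{theorem}[Homogenization]\label{thm:homogenization}
Let Assumption~\ref{a:rho} hold. There is a constant $D=D(m,\beta,\rho)$ with
$$
0<D<\infty
$$
such that, under every $\bP'\ll\bP$, the process $q_\eps(t):=\eps q(t/\eps^2)$ converges weakly in $C([0,T];\R^3)$, as $\eps\to0$, to $\sqrt{2D}$ times a standard Brownian motion. Under $\bP$,
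\begin{equation}\label{e:green_kubo}
D=\lim_{t\to\infty}\frac{\bE|q(t)|^2}{6t}
=\lim_{t\to\infty}\frac13\int_0^t\Big(1-\frac st\Big)\bE\big[v(0)\cdot v(s)\big]\,ds .
\end{equation}
\end{theorem}

\begin{remark}
No parameter is assumed to be small or large. Assumption~\ref{a:rho} is a real restriction, however: it excludes compactly supported $\rho$, for which the problem remains open. We also obtain no rate of convergence in Theorem~\ref{thm:equilibrium}.
\end{remark}

\subsection{Notation}\label{sec:notation}

Replacing $(p,\fE,\fB,m,\rho)$ by $(\beta p,\sqrt\beta\,\fE,\sqrt\beta\,\fB,\beta m,\sqrt\beta\rho)$ leaves~\eqref{e:abraham} and $q$ unchanged. From now on we therefore take $\beta=1$.

The canonical bases of $\R^3$ and $\R^n$ are $(e_i)$ and $(\iota_j)$. For $\theta\in\Sp$ and $|v|\leq1$ we set
\begin{equation}\label{e:sigma_b}
P_\theta=I-\theta\otimes\theta,\qquad\sigma_\theta(v)=1-v\cdot\theta,\qquad
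b_\theta(v)=(\sigma_\theta I+\theta\otimes v)P_\theta .
\end{equation}
Thus $b_\theta(v)u=u+v\times(\theta\times u)$ for $u\perp\theta$. This is the Lorentz force of a plane wave with direction $\theta$ and electric field $u$. We often omit the arguments $\theta$ and $v=v(p)$. Note that $b^Tv=Pv$ and $\sigma\geq m^2/(2m^2+2|p|^2)$. Along a path, $\tau_\theta(t)=t-q(t)\cdot\theta$ is the retarded time, so $\dot\tau_\theta=\sigma_\theta>0$.

We put $H=L^2(\Sp;\R^3)$ and let $H^{-2}$ be the Sobolev space of order $-2$ on $\Sp$. The pairing is $\langle\cdot,\cdot\rangle$; for matrix valued $b$ we write $\langle b,h\rangle=\int b_\theta h(\theta)\,d\theta\in\R^3$. Finally, $\cS_k$ is the set of smooth functions $\R^3\times(\Sp)^k\to(\R^3)^{\otimes k}$ each of whose derivatives, including the function itself, is bounded by a polynomial in $p\in\R^3$. Multiplication by $\sigma^{\pm1}$ preserves $\cS_1$.

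\section{The Markovian Formulation}\label{sec:markov}

\subsection{Elimination of the field}

We use the translation representation of Lax and Phillips~\cite{LP}. For $w\in L^2(\R\times\Sp;\R^3)$ with $w(s,\theta)\perp\theta$, and with $c=(8\pi^2)^{-1/2}$, set
$$
\fE^\perp(x)=c\int_{\Sp}\partial_sw(x\cdot\theta,\theta)\,d\theta,\qquad
\fB(x)=c\int_{\Sp}\theta\times\partial_sw(x\cdot\theta,\theta)\,d\theta .
$$
The unitary Fourier transforms of these fields at $k=r\theta$, $r>0$, are
$$
\frac{2\pi ic}{r}\big(\widehat w(r,\theta)-\widehat w(-r,-\theta)\big),\qquad
\frac{2\pi ic}{r}\,\theta\times\big(\widehat w(r,\theta)+\widehat w(-r,-\theta)\big).
$$
Hence $w\mapsto(\fE^\perp,\fB)$ is unitary onto the pairs of divergence free $L^2$ fields, and under $\bP$ the initial value of $w$ is a transverse white noise. Let $\bar\rho(s)$ be the integral of $\rho$ over the plane $x_1=s$. Equations~\eqref{e:abraham} become
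$$
\partial_tw=-\partial_sw+c\,\bar\rho\,'(s-q\cdot\theta)P_\theta v,\qquad
\dot p=-c\iint\bar\rho\,'(s-q\cdot\theta)\,b_\theta(v)w\,ds\,d\theta .
$$
Solving the first equation and substituting in the second, we obtain the GLE
\begin{equation}\label{e:gle}
\dot p(t)=\mathcal F\big(t,q(t),v(t)\big)-\int_0^t\!\!\int_{\Sp}\gamma\big(\tau_\theta(t)-\tau_\theta(s)\big)\,b_\theta(v(t))\,v(s)\,d\theta\,ds .
\end{equation}
The memory kernel is
$$
\gamma(\tau)=\frac{c^2}{2\pi}\int_\R\xi^2|\widehat\rho(\xi)|^2e^{i\xi\tau}d\xi .
$$
The force $\mathcal F$ of the free field is centred Gaussian, affine in $v$ and independent of $p(0)$, with
\begin{equation}\label{e:fdt}
\bE\,\mathcal F(t,x,v)\otimes\mathcal F(t',x',v')=\int_{\Sp}\gamma\big(t-t'-(x-x')\cdot\theta\big)\,b_\theta(v)b_\theta(v')^T\,d\theta .
\end{equation}
Since $n\geq3$, the measure $\xi^2|\widehat\rho|^2d\xi$ has finite moments of every order less than $3$. So $\gamma$ is $C^2$, and $\mathcal F$ has a $C^1$ version by Kolmogorov's criterion. As $|v|<1$ and $|q(t)|\leq t$, the right hand side of~\eqref{e:gle} is bounded and Lipschitz in the path on bounded time intervals. Picard iteration gives a unique global solution, almost surely.

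\subsection{The auxiliary process}

The next lemma is the standard chain representation of a memory kernel~\cite{Mori}.

\begin{lemma}\label{l:chain}
There are positive constants $\lambda,\kappa,a_1,\dots,a_{n-1}$ such that
$$
\gamma(\tau)=\lambda^2(e^{\tau G})_{22}\qquad\text{for }\tau\geq0,
$$
where $G$ is the $n\times n$ matrix with nonzero entries $G_{j,j+1}=-G_{j+1,j}=a_j$ and $G_{nn}=-\kappa$.
\end{lemma}

\begin{proof}
Write $c^2|\widehat\rho(\xi)|^2=|Q(i\xi)|^{-2}$, where $Q$ is a real polynomial of degree $n$ with zeros in the open left half plane. Let $y$ be the stationary solution of $Q(d/d\tau)y=\dot{\mathsf w}$, with $\mathsf w$ a scalar Brownian motion. Then $y'$ has covariance $\gamma$. Apply the Gram--Schmidt procedure to $y,y',\dots,y^{(n-1)}$. The resulting vector $\zeta$ solves $d\zeta=G\zeta\,d\tau\pm\sqrt{2\kappa}\,\iota_n\,d\mathsf w$ for some $\kappa>0$, where $G_{ji}=0$ for $i>j+1$ and $G_{j,j+1}>0$. Its covariance is the identity, so $G+G^T=-2\kappa\,\iota_n\otimes\iota_n$. This forces the stated form of $G$. Finally, $\bE\,yy'=0$ gives $\zeta_2=y'/\lambda$ with $\lambda^2=\gamma(0)$.
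\end{proof}

We set $a_0=a_n=0$. For $X=(p,z)$ in $\cX:=\R^3\times(H^{-2})^n$, with $z=(z_1,\dots,z_n)$, consider
\begin{subequations}\label{e:sde}
\begin{align}
dp&=\lambda\langle b,z_2\rangle\,dt,\label{e:sde_p}\\
dz&=\big(\sigma Gz-\lambda\,\iota_2Pv\big)\,dt+\sqrt{2\kappa\sigma}\,\iota_n\,dW,\label{e:sde_z}
\end{align}
\end{subequations}
where $W$ is a cylindrical Brownian motion on $H$. Let $\mu$ be the law on $\cX$ under which $p$ has the density~\eqref{e:juttner} and $z_1,\dots,z_n$ are independent white noises over $H$, independent of $p$.

\begin{prop}\label{p:markov}
(i) Equation~\eqref{e:sde} has a unique global solution for every initial condition, and $\mu$ is invariant. The time reversal of the stationary solution has the law of the stationary solution of~\eqref{e:sde} with $\lambda,a_1,\dots,a_{n-1}$ replaced by their negatives.

(ii) If $X_0\sim\mu$, then the component $p(\cdot)$ has the same law as the solution of~\eqref{e:gle} under $\bP$.
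\end{prop}

The proof is in Appendix~\ref{app:markov}. In what follows $X_t$ is the stationary solution, $e^{t\cL}$ is its Markov semigroup and $q(t)=\int_0^tv\,ds$.

\subsection{A nondegeneracy lemma}

For $|v|<1$ define $T_v:H\to\R^3$ by $T_vh=\langle\sigma^{-1}b,h\rangle$. From $\sigma^{-1}b=P+\sigma^{-1}\theta\otimes Pv$ we see that the derivative of $\sigma^{-1}b$ with respect to $v$ in the direction $\xi\in\R^3$ is $\sigma^{-2}\theta\otimes b^T\xi$. Hence
\begin{equation}\label{e:Tstar}
T_v^*\alpha+(\partial_\xi T_v)^*\alpha'=\sigma^{-2}b^T\big(\sigma\alpha+(\alpha'\cdot\theta)\xi\big),\qquad\alpha,\alpha'\in\R^3 .
\end{equation}

\begin{lemma}\label{l:nondeg}
Let $|v|\leq1$ and $\xi\neq0$. If $b_\theta^T(\sigma_\theta\alpha+(\alpha'\cdot\theta)\xi)=0$ for all $\theta$, then $\alpha=\alpha'=0$. Moreover, there are $\varphi_i,\psi_i\in\cS_1$, $i=1,2,3$, with
\begin{equation}\label{e:dual}
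T_v\varphi_i=e_i,\qquad T_v\psi_i=0,\qquad(\partial_{v_1}T_v)\psi_i=e_i .
\end{equation}
\end{lemma}

\begin{proof}
For $\theta\neq v$ the matrix $b_\theta$ has rank two, because $Pb=\sigma P$, and $b_\theta^T(\theta-v)=0$. So $\sigma_\theta\alpha+(\alpha'\cdot\theta)\xi$ is a multiple of $\theta-v$. It also lies in the span of $\alpha$ and $\xi$, which does not contain $\theta-v$ for a dense set of $\theta$. It therefore vanishes identically. Averaging over $\Sp$ gives $\alpha=0$, and then $\alpha'=0$.

It follows that the six elements $\sigma b^Te_i$ and $\theta_ib^Te_1$ of $H$ are linearly independent for all $|v|\leq1$. Their dual basis, within their span, is polynomial in $\theta$ and smooth in $v$ on the closed ball. By~\eqref{e:Tstar}, multiplying it by $\sigma^2$ gives the functions $\varphi_i,\psi_i$.
\end{proof}

Taking $\alpha'=0$, we also see that $\int\sigma^l\,bb^Td\theta$ is positive definite, uniformly in $|v|\leq1$, for each $l\geq0$.

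\section{Convergence to Equilibrium}\label{sec:equilibrium}

The following proposition plays the role of a Poincar\'e inequality.

\begin{prop}\label{p:poincare}
Let $f_k,g_k,h_k$ be uniformly bounded measurable functions on $\cX$. If
$$
f_k(X_0)-g_k(X_1)\to0\quad\text{and}\quad g_k(X_0)-h_k(X_1)\to0
$$
in probability, then $\Var_\mu f_k\to0$.
\end{prop}

\subsection{Proof of Theorem~\ref{thm:equilibrium}}

We first show that
\begin{equation}\label{e:mixing}
\lim_{t\to\infty}\ \sup_{|F|\leq1}\Var_\mu(e^{t\cL}F)=0 .
\end{equation}
The supremum is nonincreasing in $t$. Take any sequence with $|F_k|\leq1$. The norms $\|e^{j\cL}F_k\|$ in $L^2(\mu)$ decrease with $j$, so for some $j\leq k-2$,
$$
\|e^{j\cL}F_k\|^2-\|e^{(j+2)\cL}F_k\|^2\leq\frac2{k-1}.
$$
Put $h_k=e^{j\cL}F_k$, $g_k=e^{\cL}h_k$ and $f_k=e^{\cL}g_k$. Then
$$
\bE|g_k(X_0)-h_k(X_1)|^2+\bE|f_k(X_0)-g_k(X_1)|^2=\|h_k\|^2-\|f_k\|^2\to0 .
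$$
By Proposition~\ref{p:poincare}, $\Var_\mu(e^{k\cL}F_k)\leq\Var_\mu f_k\to0$. This proves~\eqref{e:mixing}.

The law of $p(\cdot)$ under $\bP'$ has a density $\phi$ with respect to the stationary law. By approximation in $L^1$ we may assume that $\phi$ is bounded and depends only on the path up to some time $T$. Given a set $\Gamma$ of paths, let $F(x)$ be the probability that $p(\cdot)\in\Gamma$ when $X_0=x$. For $t>T$ the Markov property gives
$$
\big|\bP'(p(t+\cdot)\in\Gamma)-\bP(p(\cdot)\in\Gamma)\big|
\leq\|\phi\|_\infty\big(\Var_\mu e^{(t-T)\cL}F\big)^{1/2}.
$$
By~\eqref{e:mixing} this tends to zero uniformly in $\Gamma$. \qed

\subsection{A reference measure}\label{sec:reference}

We begin by computing the time derivatives of the force. For $y=(y_0,\dots,y_{n-1})\in\R^{3n}$, with $v,\sigma,b$ evaluated at $p=y_0$, define $\Phi_0=\lambda\langle b,z_2\rangle$ and
$$
\Phi_{j+1}=\sum_{i\leq j}(y_{i+1}\cdot\nabla_{y_i})\Phi_j+D_z\Phi_j\big[\sigma Gz-\lambda\iota_2Pv\big],\qquad0\leq j\leq n-2 .
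$$
Each $\Phi_j(y;z)$ depends on $y$ only through $y_0,\dots,y_j$ and is affine in $z$. We call its linear part $\Phi_j^\lin(y)$. For $j\leq n-2$ it involves only $z_1,\dots,z_{j+2}$, and the term containing $z_{j+2}$ is $c_j\langle\sigma^jb,z_{j+2}\rangle$, with $c_j=\lambda a_2\cdots a_{j+1}$. Set
$$
Kh=c_{n-2}\sqrt{2\kappa}\,\langle\sigma^{n-3/2}b,h\rangle,\qquad\Sigma=(KK^*)^{1/2},\qquad O=K^*\Sigma^{-1}.
$$
These depend on $p$. The map $O:\R^3\to H$ is an isometry, and $KO=\Sigma$. By Lemma~\ref{l:nondeg}, $\Sigma$ is uniformly positive definite and is bounded together with all its derivatives.

Suppose that $p(t)$ is any adapted $C^{n-1}$ path, that $y=(p,\dot p,\dots,p^{(n-1)})$, and that $z$ solves~\eqref{e:sde_z} along $p$. Then $F=\lambda\langle b,z_2\rangle$ satisfies
\begin{equation}\label{e:derivatives}
F^{(j)}=\Phi_j(y;z)\quad(j\leq n-2),\qquad dF^{(n-2)}=\Phi_{n-1}(y;z)\,dt+K\,dW .
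\end{equation}

Define $J=(J_0,\dots,J_{n-1}):\cX\to\R^{3n}$ by $J_0=p$ and $J_{j+1}=\Phi_j(J_0,\dots,J_j;z)$. We condition $\mu$ successively on $J_0,J_1,\dots$. Once $J_0,\dots,J_j$ are fixed, $J_{j+1}$ is affine in $z$. It is a nondegenerate Gaussian vector, because $z_{j+2}$ is still an independent white noise. We conclude that:
\begin{itemize}
\item the law $\nu$ of $J$ has a strictly positive density on $\R^{3n}$;
\item given $J=y$, the variable $z$ is a constant plus a white noise over
$$
\mathcal T_y=\{\delta\in H^n:\ \Phi_j^\lin(y)\delta=0,\ j\leq n-2\}.
$$
\end{itemize}

Now take, under a probability $\bP^0$, three independent objects: $X_0\sim\mu$, a Brownian motion $B$ in $\R^3$, and a cylindrical Brownian motion $\widetilde W$ on $H$. On $[0,1]$ solve
\begin{equation}\label{e:Y}
dY_j=Y_{j+1}\,dt\quad(j\leq n-2),\qquad dY_{n-1}=\Sigma(Y_0)\,dB,\qquad Y(0)=J(X_0).
\end{equation}
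Put $p=Y_0$, and let $z$ solve~\eqref{e:sde_z} with
\begin{equation}\label{e:W}
dW:=(I-OO^*)\,d\widetilde W+O\,(dB-g\,dt),\qquad g=\Sigma^{-1}\Phi_{n-1}(Y;z).
\end{equation}
Given $Y$, this equation is affine in $z$, so it has a unique global solution. By~\eqref{e:derivatives}, $dF^{(n-2)}=\Sigma\,dB=dY_{n-1}$. Also $F^{(j)}(0)=Y_{j+1}(0)$ for $j\leq n-2$. Hence $F=\dot p$. Thus $X=(p,z)$ satisfies~\eqref{e:sde} with this $W$, and $Y(t)=J(X_t)$.

Let $\mathcal E_t=\exp(\int_0^tg\cdot dB-\frac12\int_0^t|g|^2ds)$, and let $t_R$ be the minimum of $1$ and the time at which $\int_0^t|g|^2ds$ reaches $R$. Under $\mathcal E_{t_R}\bP^0$, Girsanov's theorem shows that $X$ solves~\eqref{e:sde}, driven by a cylindrical Brownian motion, up to time $t_R$. Since $g$ is a continuous function of $X$ and~\eqref{e:sde} does not explode, the probability of $\{t_R<1\}$ under this measure tends to zero as $R\to\infty$. So $\mathcal E_1$ has mean one. Under $\mathcal E_1\bP^0$, which is \emph{equivalent} to $\bP^0$, the process $X$ is the stationary solution on $[0,1]$. Almost sure statements and convergence in probability are therefore the same for the two measures.

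\subsection{Control along a given path}

The auxiliary variables can be steered without changing the force, provided that the particle accelerates.

\begin{lemma}\label{l:control}
Let $p\in C^{n-1}([0,1];\R^3)$ be nonconstant, and let $y=(p,\dots,p^{(n-1)})(0)$. There is a constant $C$, depending on the path, with the following property. For each $\delta^0\in\mathcal T_y$ there is $h\in L^2([0,1];H)$ with $\|h\|\leq C\|\delta^0\|$ such that the solution of
\begin{equation}\label{e:control}
\dot\delta=\sigma G\delta+\sqrt{2\kappa\sigma}\,\iota_nh,\qquad\delta(0)=\delta^0,
\end{equation}
satisfies $\delta(1)=0$ and $\langle b,\delta_2(t)\rangle=0$ for all $t$.
\end{lemma}

\begin{proof}
Any $\eta\in C^n([0,1];H)$ determines a solution of the differential equation in~\eqref{e:control}. Indeed, put $\delta_1=\eta$ and $\delta_{j+1}=(\sigma^{-1}\dot\delta_j+a_{j-1}\delta_{j-1})/a_j$ for $j<n$, and read off $h$ from the last component. Then $\|h\|\leq C\|\eta\|_{C^n}$, the value $\delta(t)$ is a linear function of $\eta(t),\dots,\eta^{(n-1)}(t)$, and $a_1\langle b,\delta_2\rangle=T_v\dot\eta$.

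Let $\eta^0$ be the first component of the solution of~\eqref{e:control} with $h=0$. It is of class $C^n$. Choose a smooth $\chi$ equal to $1$ near $t=0$ and to $0$ near $t=1$, and put
$$
r(t)=T_{v(t)}\frac d{dt}(\chi\eta^0)\in C^{n-1}([0,1];\R^3).
$$
The linear version of~\eqref{e:derivatives} and the condition $\delta^0\in\mathcal T_y$ give $r^{(j)}(0)=0$ for $j\leq n-2$.

Let $\Pi_s$ be the orthogonal projection of $H$ onto $\ker T_{v(s)}$. Choose a smooth $\vartheta\geq0$, compactly supported in $(0,1)$ and positive on an interval $I$ on which $\dot v\neq0$. For $\zeta\in H$ define
$$
\eta(t)=\chi(t)\eta^0(t)+\int_0^t\Big(\vartheta(s)\Pi_s\zeta-\sum_ir_i(s)\varphi_i(p(s))\Big)\,ds .
$$
Then $T_v\dot\eta=0$ by~\eqref{e:dual}, and $\eta$ has the same derivatives as $\eta^0$ at $t=0$ up to order $n-1$. Near $t=1$ the function $\eta$ is constant. It vanishes there if
$$
\Gamma\zeta=\int_0^1\sum_ir_i\varphi_i\,ds,\qquad\text{where }\ \Gamma=\int_0^1\vartheta(s)\Pi_s\,ds .
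$$
It remains to show that $\Gamma$ has a bounded inverse. Since $I-\Pi_s$ has rank three, $\Gamma$ is a positive multiple of the identity plus a compact operator, so injectivity suffices. If $\Gamma\zeta=0$, then $\Pi_s\zeta=0$ for $s\in I$. Thus $\zeta=T_{v(s)}^*\alpha(s)$, where $\alpha=(T_vT_v^*)^{-1}T_v\zeta$ is $C^1$. Differentiation gives $T_v^*\dot\alpha+(\partial_{\dot v}T_v)^*\alpha=0$. By~\eqref{e:Tstar} and Lemma~\ref{l:nondeg}, $\alpha=0$, and so $\zeta=0$.
\end{proof}

Let $\cG=\sigma(Y(0),B)$. The whole path $Y$, and hence $q$, is $\cG$-measurable. For bounded $f$ on $\cX$ we write $\bar f(y)=\mu(f\,|\,J=y)$.

\begin{lemma}\label{l:fibre}
Let $f_k:\cX\to\R$ and the random variables $V_k$ be uniformly bounded, with $V_k$ measurable with respect to $\cG\vee\sigma(X_1)$. If $f_k(X_0)-V_k\to0$ in probability, then $f_k-\bar f_k\circ J\to0$ in $L^2(\mu)$.
\end{lemma}

\begin{proof}
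We work under $\bP^0$ and condition on $\cG$. Almost surely $p$ is nonconstant, because $Y_{n-1}$ has nonzero quadratic variation. With $y=Y(0)$, the pair $(z(0),\widetilde W)$ is now generated by an isonormal Gaussian process over
$$
\fh=\mathcal T_y\oplus L^2([0,1];H).
$$
The variable $z(0)$ is generated by $\fh_0=\mathcal T_y\oplus\{0\}$. The equation for $z$ is affine, with coefficients that are now deterministic. So $z(1)$ is generated by $\fh_1=(\ker\Lambda)^\perp$, where $\Lambda(\delta^0,h)=\delta(1)$ and
\begin{equation}\label{e:closed_loop}
\dot\delta=\sigma G\delta+\sqrt{2\kappa\sigma}\,\iota_n\big((I-OO^*)h-O\Sigma^{-1}\Phi_{n-1}^\lin\delta\big),\qquad\delta(0)=\delta^0 .
\end{equation}

Take $\delta$ and $h$ from Lemma~\ref{l:control}. Differentiating $\langle b,\delta_2\rangle=0$ a total of $n-1$ times gives $\Phi_{n-1}^\lin\delta+Kh=0$. Since $\Sigma^{-1}K=O^*$, the pair $(\delta,h)$ also solves~\eqref{e:closed_loop}. Hence $(\delta^0,h)\in\ker\Lambda$, and
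$$
\operatorname{dist}\big((\delta^0,0),\fh_1\big)\geq\frac{\|\delta^0\|^2}{\|(\delta^0,h)\|}\geq\frac{\|\delta^0\|}{\sqrt{1+C^2}} .
$$
Theorem~\ref{t:gauss} now yields, almost surely,
$$
\Var^0\big(f_k(X_0)\,|\,\cG\big)\leq(1+C^2)\,\bE^0\big[(f_k(X_0)-V_k)^2\,|\,\cG\big],
$$
where $C$ is finite and does not depend on $k$. Every subsequence has a further subsequence along which the right hand side tends to zero almost surely. By bounded convergence, the expectation of the left hand side tends to zero. Since $B$ is independent of $X_0$, this expectation equals $\|f_k-\bar f_k\circ J\|^2_{L^2(\mu)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:poincare}]
By Lemma~\ref{l:fibre}, both $f_k-\bar f_k\circ J$ and $g_k-\bar g_k\circ J$ tend to zero in $L^2(\mu)$. By stationarity,
$$
\bar f_k(Y(0))-\bar g_k(Y(1))\to0\quad\text{in probability}.
$$
By Theorem~\ref{t:density}, the law of $(Y(0),Y(1))$ under $\bP^0$ is equivalent to Lebesgue measure, and hence to $\nu\otimes\nu$. Therefore
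$$
\Var_\nu\bar f_k\leq\iint|\bar f_k(y)-\bar g_k(y')|^2\,\nu(dy)\,\nu(dy')\to0 .\qedhere
$$
\end{proof}

\section{Bounds on the Displacement}\label{sec:bounds}

Let $\cC$ be the set of finite sums of functions
$$
\langle k(p),z_{j_1}\otimes\dots\otimes z_{j_l}\rangle,\qquad k\in\cS_l,\quad l\geq0 .
$$
It is an algebra of smooth functions on $\cX$, contained in $L^r(\mu)$ for all $r<\infty$. We write $\partial_j[h]$ for the derivative in the variable $z_j$ in the direction $h$. On $\cC$ the generator of~\eqref{e:sde} is $\cL=A+S$, where
\begin{align*}
A&=\lambda\langle b,z_2\rangle\cdot\nabla_p-\lambda\,\partial_2[Pv]
+\sum_{j=1}^{n-1}a_j\big(\partial_j[\sigma z_{j+1}]-\partial_{j+1}[\sigma z_j]\big),\\
S&=\kappa\operatorname{tr}(\sigma D_{z_n}^2)-\kappa\,\partial_n[\sigma z_n].
\end{align*}
Both operators preserve $\cC$. The reversed process has generator $\widehat\cL=S-A$.

For $h\in\cS_1$, integration by parts in $L^2(\mu)$ gives
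$$
\partial_j[h]^*=-\partial_j[h]+\langle h,z_j\rangle,\qquad\partial_{p_i}^*=-\partial_{p_i}+v_i .
$$
Moreover $A^*=-A$. For the sum over $j$, this holds because at fixed $p$ it generates a rotation of the white noise $z$. For the first two terms, it follows from $v\cdot\langle b,z_2\rangle=\langle Pv,z_2\rangle$ and $\operatorname{div}_p\langle b,z_2\rangle=0$. The last identity holds because $\nabla_pv$ is symmetric and $b$ depends on $v$ only through a cross product.

\begin{prop}\label{p:decomposition}
For each $i$ there are $f,\widehat f\in\cC$ such that $v_i=\cL f+\widehat\cL\widehat f$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:bounds}]
By It\^o's formula,
$$
\int_0^t\cL f(X_s)\,ds=f(X_t)-f(X_0)-M_t,
$$
where $M$ is a martingale with bracket $2\kappa\int_0^t\|\sqrt\sigma D_{z_n}f(X_s)\|_H^2\,ds$. The integrand has moments of all orders. Stationarity and the Burkholder--Davis--Gundy inequality bound the $L^r$ norm of the left hand side by $C(1+\sqrt t)$. The same argument, applied to $(X_{t-s})_{s\leq t}$, bounds $\int_0^t\widehat\cL\widehat f(X_s)\,ds$. So $\|q(t)\|_{L^r}\leq C(1+\sqrt t)$ by Proposition~\ref{p:decomposition}. For $t\leq1$ we use $|q(t)|\leq t$.
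\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:decomposition}]
Put $\mathcal I=A\cC+S\cC=\cL\cC+\widehat\cL\cC$. Consider the algebra of linear operators on $\cC$ that have an adjoint preserving $\cC$, and let $\fM$ be the set of those operators $Z$ for which $Z^*\cC\subset\mathcal I$. Since $(UZ)^*=Z^*U^*$, the set $\fM$ is a left ideal. In particular it is closed under commutators and under left multiplication by elements of $\cC$. Clearly $A\in\fM$. As $v_i=\partial_{p_i}^*1$, it suffices to prove that $\partial_{p_i}\in\fM$.

\emph{Step 1: the noise.} Expand an element of $\cC$ in Wick monomials with respect to $z_n$. On a term of degree $l$ in $z_n$, the operator $S$ multiplies the kernel by $-\kappa(\sigma_{\theta_1}+\dots+\sigma_{\theta_l})$. For $l\geq1$ this factor has a reciprocal whose derivatives grow at most polynomially in $p$. So $S\cC$ contains every element of $\cC$ with zero conditional mean given $p,z_1,\dots,z_{n-1}$. Functions of the form $\partial_n[h]^*f$ have this property. Hence $\partial_n[h]\in\fM$ for all $h\in\cS_1$.

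\emph{Step 2: the chain.} For $h\in\cS_1$ and $j\geq2$,
\begin{align*}
\big[\partial_j[h],A\big]={}&a_{j-1}\partial_{j-1}[\sigma h]-a_j\partial_{j+1}[\sigma h]
+{\bf 1}_{\{j=2\}}\,\lambda\langle b,h\rangle\cdot\nabla_p\\
&-\lambda\sum_i\langle b,z_2\rangle_i\,\partial_j[\partial_{p_i}h].
\end{align*}
We replace $h$ by $h/\sigma$ and use downward induction on $j$. The cases $j=n,\dots,3$ show that $\partial_j[h]\in\fM$ for all $j\geq2$ and $h\in\cS_1$. The case $j=2$ then gives
$$
Z[h]:=a_1\partial_1[h]+\lambda\,(T_vh)\cdot\nabla_p\in\fM,\qquad h\in\cS_1 .
$$

\emph{Step 3: the Doppler commutator.} The matrix $(\nabla_pv)^{-1}=\sqrt{m^2+|p|^2}\,(I+p\otimes p/m^2)$ and its derivatives grow polynomially. Hence $\partial_{v_1}=(\nabla_pv)^{-1}e_1\cdot\nabla_p$ preserves $\cS_1$. By~\eqref{e:dual}, a combination $h_0\in\cS_1$ of the $\varphi_i$ satisfies $Z[h_0]=a_1\partial_1[h_0]+\partial_{v_1}$. Also $Z[\psi_i]=a_1\partial_1[\psi_i]$, and differentiating $T_v\psi_i=0$ gives $T_v\partial_{v_1}\psi_i=-e_i$. Therefore
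$$
\big[Z[h_0],Z[\psi_i]\big]=a_1\partial_1[\partial_{v_1}\psi_i]=Z[\partial_{v_1}\psi_i]+\lambda\,\partial_{p_i}.
$$
This shows that $\partial_{p_i}\in\fM$.
\end{proof}

\begin{remark}
In the dipole approximation $\sigma$ is replaced by $1$ and $b$ by $P$. Then $T_v$ does not depend on $v$, no functions $\psi_i$ exist, and $p-(\lambda/a_1)\langle P,z_1\rangle$ is conserved.
\end{remark}

\section{The Homogenization Theorem}\label{sec:homogen}

We solve the Poisson equation $-\cL u=v$ in the following sense. No integrability of $u$ is claimed, and none is needed.

\begin{prop}\label{p:poisson}
There are a measurable $u:\cX\to\R^3$ and a square integrable function $N$ of $(X_t)_{0\leq t\leq1}$, with $\bE[N\,|\,X_0]=0$, such that almost surely
\begin{equation}\label{e:poisson}
q(1)=N+u(X_0)-u(X_1).
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:homogenization}]
Summing the time shifts of~\eqref{e:poisson} gives
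$$
q(k)=M_k+u(X_0)-u(X_k),\qquad k\in\mathbb N .
$$
Here $M$ is a martingale with stationary square integrable increments, which are ergodic by~\eqref{e:mixing}. By stationarity, $\eps u(X_k)\to0$ in probability, uniformly in $k$. Since $|v|<1$, Theorem~\ref{t:mclt} shows that the finite dimensional distributions of $q_\eps$ converge to those of a Brownian motion with covariance $\bE\,N\otimes N$. The law of $q$ is rotation invariant, so this matrix equals $2DI$ for some $D\in[0,\infty)$.

Theorem~\ref{thm:bounds} and stationarity give $\bE|q_\eps(t)-q_\eps(s)|^4\leq C|t-s|^2$. This proves tightness, and hence weak convergence under $\bP$. It also makes $|q(t)|^2/t$ uniformly integrable, which gives~\eqref{e:green_kubo}.

Next let $\bP'\ll\bP$. For fixed $t_0$, the processes $q_\eps(t)$ and $\eps\big(q(t_0+t/\eps^2)-q(t_0)\big)$ differ by at most $2\eps t_0$. By Theorem~\ref{thm:equilibrium}, if $t_0$ is large, the law of the second process under $\bP'$ is close in total variation to the law of $q_\eps$ under $\bP$, uniformly in $\eps$. So the limit under $\bP'$ is the same.

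It remains to prove that $D>0$. Suppose that $D=0$. Then $N=0$, and $u(X_0)=u(X_1)+q(1)$ almost surely. We use the construction of Section~\ref{sec:reference}, in which $q(1)$ is $\cG$-measurable. Apply Lemma~\ref{l:fibre} to the constant sequences
$$
f=\arctan u_1,\qquad V=\arctan\big(u_1(X_1)+q_1(1)\big).
$$
It shows that $u_1=U\circ J$ $\mu$-almost everywhere, for some measurable $U$. Consequently
\begin{equation}\label{e:graph}
q_1(1)=U(Y(0))-U(Y(1))\qquad\bP^0\text{-almost surely}.
\end{equation}
Under $\bP^0$ the pair $(q,Y)$ is a finite dimensional diffusion, given by~\eqref{e:Y} and $dq=v(Y_0)\,dt$. Its noise spans the directions $y_{n-1}$. Successive brackets with the drift give the directions $y_{n-2},\dots,y_0$, and finally $q$, since $\nabla_pv$ is invertible. By Theorem~\ref{t:hormander}, the conditional law of $(q(1),Y(1))$ given $Y(0)$ has a density. But~\eqref{e:graph} confines this pair to a Lebesgue null set, which is a contradiction.
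\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:poisson}]
We treat one component at a time and drop its index. For $k\in\mathbb N$ define the bounded function
$$
u_k(x)=\int_0^\infty e^{-t/k}e^{t\cL}v(x)\,dt=\frac1k\int_0^\infty e^{-t/k}\,\bE[q(t)\,|\,X_0=x]\,dt .
$$
Theorem~\ref{thm:bounds} gives $\|u_k\|_{L^2(\mu)}\leq C\sqrt k$. By the Markov property,
$$
N_t^k=u_k(X_t)-u_k(X_0)+q(t)-\frac1k\int_0^tu_k(X_s)\,ds
$$
is a martingale with stationary increments. Estimating each term at $t=k$, we get
$$
k\,\bE|N_1^k|^2=\bE|N_k^k|^2\leq Ck .
$$
So $(N_1^k)$ is bounded in $L^2$. By weak compactness and Mazur's lemma, there are convex combinations of $\{N_1^k:k\geq l\}$ that converge in $L^2$, as $l\to\infty$, to some $N$ with $\bE[N\,|\,X_0]=0$. Let $\widetilde u_l$ be the same combinations of the $u_k$. Since $u_k/k\to0$ in $L^2(\mu)$,
\begin{equation}\label{e:increments}
\widetilde u_l(X_1)-\widetilde u_l(X_0)\to N-q(1)\quad\text{in }L^2 .
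\end{equation}

Let $l$ and $l'$ tend to infinity along arbitrary sequences. Put $w=\widetilde u_l-\widetilde u_{l'}$, and let $f$ be the truncation to $[-1,1]$ of $w$ minus a median of $w$. By~\eqref{e:increments}, $f(X_1)-f(X_0)\to0$ in $L^2$. Proposition~\ref{p:poincare}, with all three functions equal to $f$, gives $\Var_\mu f\to0$. As $0$ is a median of $f$, it follows that $f\to0$ in measure. Hence $w(x)-w(x')\to0$ in $\mu\otimes\mu$-measure.

We have shown that $\widetilde u_l(x)-\widetilde u_l(x')$ is a Cauchy sequence in measure. Along a subsequence it converges almost everywhere. By Fubini's theorem we can fix $x'$ so that $u(x)=\lim_l(\widetilde u_l(x)-\widetilde u_l(x'))$ exists for $\mu$-almost every $x$. Now~\eqref{e:increments} gives~\eqref{e:poisson}.
\end{proof}

\appendix

\section{Background Results}\label{app:background}

We state the quoted results in the form in which they are used.

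\begin{theorem}[Gaussian maximal correlation; see~\cite{Janson}]\label{t:gauss}
Consider an isonormal Gaussian process over a Hilbert space $\fh$. Let $\fh_0,\fh_1$ be closed subspaces such that $\operatorname{dist}(\ell,\fh_1)^2\geq c\|\ell\|^2$ for all $\ell\in\fh_0$, where $0<c\leq1$. If $U$ and $V$ are square integrable and measurable with respect to the variables indexed by $\fh_0$ and $\fh_1$, respectively, then $\bE(U-V)^2\geq c\Var U$.
\end{theorem}

Indeed, conditioning on $\fh_1$ acts on the $k$-th Wiener chaos as the $k$-th tensor power of the orthogonal projection onto $\fh_1$. On $\fh_0$ this projection has norm at most $\sqrt{1-c}$.

\begin{theorem}[a special case of {\cite[Thm.~1.1]{DM}}]\label{t:density}
Let $\Sigma$ be bounded and Lipschitz, with $\Sigma\Sigma^T$ uniformly positive definite. For every deterministic initial point, the solution of the system~\eqref{e:Y} has at time $1$ a density that is bounded above and below by positive multiples of Gaussian densities.
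\end{theorem}

\begin{theorem}[H\"ormander; see {\cite[Sec.~2.3]{Nualart}}]\label{t:hormander}
Consider a finite dimensional Stratonovich equation whose coefficients are smooth, with bounded derivatives of every positive order. Suppose that the noise vector fields, together with their iterated brackets with one another and with the drift, span the whole space at the initial point. Then the solution has a density at every positive time.
\end{theorem}

\begin{theorem}[Martingale invariance principle; see {\cite[Sec.~18]{Bill}}]\label{t:mclt}
Let $M_k$ be a martingale in $\R^d$, with $M_0=0$ and with stationary, ergodic, square integrable increments. Then $\eps M_{\lfloor t/\eps^2\rfloor}$ converges weakly to a Brownian motion with covariance $\bE\,M_1\otimes M_1$.
\end{theorem}

\section{Proof of Proposition~\ref{p:markov}}\label{app:markov}

\emph{Part (i).} The embedding $H\subset H^{-2}$ is Hilbert--Schmidt, so $\mu$ is carried by $\cX$. For the same reason, multiplication by $\sqrt\sigma$ is a Hilbert--Schmidt map from $H$ to $H^{-2}$, bounded and locally Lipschitz as a function of $p$. Since $\sigma$, $b$ and $Pv$ are polynomials in $(v,\theta)$, the drift in~\eqref{e:sde} is locally Lipschitz on $\cX$ and has linear growth. There are no unbounded operators. Hence there is a unique global solution, and it is a Markov process~\cite[Ch.~7]{DZ}.

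Let $\pi_N$ be the projection onto the spherical harmonics of degree at most $N$. Apply $\pi_N$ to $z(0)$ and to the right hand side of~\eqref{e:sde_z}. This gives a nonexplosive finite dimensional diffusion with smooth coefficients and generator $A_N+S_N$. The vector field $A_N$ is divergence free and conserves $\sqrt{m^2+|p|^2}+\frac12\|z\|_{H^n}^2$. At fixed $p$, the operator $S_N$ is the symmetric Ornstein--Uhlenbeck operator in $z_n$ with matrix $\kappa\,\pi_N\sigma\pi_N$. So the projection of $\mu$ is invariant, and the reversed process has generator $S_N-A_N$. This is the same system with the signs of $\lambda$ and the $a_j$ changed.

The projected coefficients converge pointwise, and they satisfy the local Lipschitz and growth bounds uniformly in $N$. By localization and Gronwall's lemma, the solutions converge in probability, locally uniformly in time, for both choices of sign. Invariance and the statement on time reversal pass to the limit.

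\medskip
\emph{Part (ii).} First let $v(t)$ be deterministic and piecewise constant, with $|v|<1$. Let $z$ solve~\eqref{e:sde_z} along this path, with white noise initial data. Then $z$ is Gaussian, with mean
$$
-\lambda\int_0^te^{(\tau_\theta(t)-\tau_\theta(s))G}\iota_2\,P_\theta v(s)\,ds .
$$
Since $G+G^T=-2\kappa\,\iota_n\otimes\iota_n$, its covariance for $t\geq s$ is
$$
\operatorname{Cov}\big(\langle h,z_i(t)\rangle,\langle h',z_j(s)\rangle\big)
=\int_{\Sp}\big(e^{(\tau_\theta(t)-\tau_\theta(s))G}\big)_{ij}\,h\cdot h'\,d\theta .
$$
By Lemma~\ref{l:chain} and~\eqref{e:fdt}, the process $\lambda\langle b,z_2(t)\rangle$ has the same law as the right hand side of~\eqref{e:gle} evaluated along this path.

To pass to random paths, fix a step $\Delta>0$ and let $[\,\cdot\,]$ denote rounding to the lattice $\Delta^2\mathbb Z^3$. In each of the two models define
$$
p_0=[p(0)],\qquad p_{k+1}=[p_k+\Delta F_k],
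$$
and use the velocity $v(p_k)$ on $[k\Delta,(k+1)\Delta)$. Here $F_k$ is the force at time $k\Delta$ along this path. In the first model it is the right hand side of~\eqref{e:gle}. In the second it is $\lambda\langle b,z_2\rangle$, where $z$ solves~\eqref{e:sde_z} with the piecewise constant velocity.

Fix lattice points $l_0,\dots,l_N$. The event $\{p_k=l_k,\ k\leq N\}$ is the event that $[p(0)]=l_0$ and $[l_k+\Delta F_k]=l_{k+1}$ for $k<N$, with the forces computed along the \emph{deterministic} path with velocities $v(l_k)$. In both models $p(0)$ is independent of these forces. By the previous computation, the event has the same probability in the two models. So the two schemes have the same law.

The rounding errors add up to $O(\Delta)$ on bounded time intervals. As $\Delta\to0$, the first scheme converges almost surely to the solution of~\eqref{e:gle}, by the pathwise Lipschitz bound and Gronwall's lemma. The second converges in probability to the component $p$ of the solution of~\eqref{e:sde}, by the bounds in part (i). The two limits therefore have the same law. \qed

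\end{document}
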